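\documentclass[reqno,oneside,a4paper]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{Definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\ii}{{\rm i}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\CJ}{\mathcal J}
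\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Vav}{V_{\rm av}}

\begin{document}
\title[Maximal growth of Sobolev norms on compact manifolds]{Hidden Harmonic Oscillator and Maximal Growth of Sobolev Norms on Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Schr\"odinger equation on a closed Riemannian manifold with a smooth bounded time-dependent potential, the $H^s$-norm of a solution is $O(t^{s/2})$. On flat tori, on Zoll manifolds and in other integrable geometries, it is known to be $O(t^\epsilon)$ for every $\epsilon>0$. We prove that on general manifolds the first bound cannot be improved at all.

On an explicit four-dimensional nilmanifold, the time periodic potential $\varepsilon\cos(y+2t)$, for any $\varepsilon\ne0$, makes the $H^s$-norm grow exactly like $t^{s/2}$, for every $s>0$ and all initial data outside a hyperplane. The Floquet operator has absolutely continuous spectrum (Theorem \ref{main1}). With a smooth non-periodic potential, the same growth occurs on every closed manifold of dimension at least three, for a suitable metric. On the torus this metric can be taken arbitrarily $C^\infty$-close to the flat one, so Bourgain's $t^\epsilon$ bound is unstable under perturbation of the metric (Theorem \ref{main2}).
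\end{abstract}

\maketitle

\section{Introduction of the Main Results}

This paper determines how fast a smooth potential can make Sobolev norms grow on a compact manifold. Let $(M,g)$ be a closed Riemannian manifold with Laplace--Beltrami operator $\Delta_g$. We consider
\begin{equation}\label{eq}
\ii\partial_t\psi=\left(-\Delta_g+V(t,\cdot)\right)\psi,\qquad V\in C_b^\infty(\R\times M,\R),
\end{equation}
where ``$C_b^\infty$'' means that $V$ and all its derivatives are bounded. The $L^2$-norm is conserved. The energy varies at a bounded rate, as it does along the trajectories of the classical Hamiltonian $|\xi|_g^2+V$. This gives the elementary bound (see Lemma \ref{upper})
\begin{equation}\label{univ}
\|\psi(t)\|_s\lesssim \la t\ra^{\frac s2}\|\psi(0)\|_s,\qquad s\ge0,
\end{equation}
where $\|\cdot\|_s$ is the norm of $H^s(M)$. We ask whether (\ref{univ}) can be attained, in the following strong sense.

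\begin{Definition}\label{def}{\bf (Maximal growth)}
Eq. (\ref{eq}) has {\it maximal growth} if there is $\psi_*\in C^\infty(M)\setminus\{0\}$ with the following property. For every $s>0$ and every $\psi(0)\in H^s(M)$ with $\la\psi(0),\psi_*\ra\ne0$, there is $C>1$ such that
$$C^{-1}t^{\frac s2}\le\|\psi(t)\|_s\le C\,t^{\frac s2},\qquad t\ge1 .$$
\end{Definition}

These initial data form an open dense subset of $H^s(M)$, and the smooth ones form an open dense subset of $C^\infty(M)$.

\subsection{Known growth rates}

Bourgain \cite{Bou99b} discovered that on the flat torus $\T^d$ the exponent in (\ref{univ}) can be made arbitrarily small:
\begin{equation}\label{teps}
\|\psi(t)\|_s\lesssim_\epsilon\la t\ra^{\epsilon}\|\psi(0)\|_s,\qquad\forall\ \epsilon>0 .
\end{equation}
Logarithmic bounds for analytic potentials were obtained in \cite{Bou99a,Wang08}, and \cite{Bou99a} contains examples of logarithmic growth. Delort \cite{Del10} carried (\ref{teps}) over to other geometries, including Zoll manifolds. Abstract versions and unbounded perturbations were treated by Maspero-Robert \cite{MR17} and Bambusi-Gr\'ebert-Maspero-Robert \cite{BGMR21}. Arbitrary flat tori were treated by Berti-Maspero \cite{BM19} and Bambusi-Langella-Montalto \cite{BLM22}. Bambusi-Langella \cite{BL} proved (\ref{teps}) for integrable systems satisfying Nekhoroshev's steepness condition, among them compact Lie groups with bi-invariant metrics. For time periodic potentials, Howland \cite{How89} showed that growing spectral gaps, as on the circle, exclude absolutely continuous Floquet spectrum.

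Power-law growth is well understood for perturbations of the quantum harmonic oscillator (QHO for short) on $\R^n$. Liang-Luo-Zhao \cite{LLZ} classified the growth rates of all reducible quadratic Hamiltonians, and showed that they are given by the fastest classical trajectory. We refer to \cite{BGMR18,LZ26} for related results. Delort \cite{Del14} and Maspero \cite{Mas19,Mas22} obtained the rate $t^{s/2}$ with time periodic pseudo-differential perturbations of order zero. Their examples rest on an equally spaced spectrum, along which the perturbation acts as a shift. For the cubic Schr\"odinger equation on $\T^2$, unbounded orbits have recently been constructed by Chen \cite{Chen}.

For Eq. (\ref{eq}) itself, to our knowledge, no closed manifold was known on which (\ref{teps}) fails.

\subsection{Time periodic potentials on a nilmanifold}

Let $\T=\R/2\pi\Z$, and let $\CN$ be the quotient of $\R\times\T^3$ by the group generated by
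\begin{equation}\label{deck}
F(x,y,z,v)=(x+1,\ y,\ z+y,\ v+z+y).
\end{equation}
The vector fields
\begin{equation}\label{frame}
X_1=\partial_x,\qquad X_2=\partial_y+x\,\partial_z+\frac{x(x+1)}2\,\partial_v,\qquad X_3=\partial_z+x\,\partial_v,\qquad X_4=\partial_v
\end{equation}
are invariant under $F$. We give $\CN$ the real analytic metric for which they are orthonormal. Then $\CN$ is a compact quotient of the Engel group with a left-invariant metric, and it fibers over the two-torus $(\R/\Z)_x\times\T_y$.

\begin{Theorem}\label{main1}{\bf (Maximal growth with a time periodic potential)}
Let $V(t,x,y)$ be real and smooth, with periods $\pi$, $1$, $2\pi$ in $t$, $x$, $y$ respectively, and put
$$\Vav(x,y):=\frac1\pi\int_0^\pi V(t,x,y-2t)\,dt .$$
Assume that there is a smooth $1$-periodic function $\gamma:\R\to\R$ such that
\begin{equation}\label{hyp}
x\mapsto \Vav(x,\gamma(x))\ \text{ is constant},\qquad \partial_y\Vav(x,\gamma(x))>0,\quad\forall\ x\in\R .
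\end{equation}
Then Eq. (\ref{eq}) on $\CN$ has maximal growth. Moreover, the absolutely continuous spectrum of its Floquet operator (the propagator over one period) contains an arc.

In particular, this holds for $V=\varepsilon\cos(y+2t)$ with any $\varepsilon\in\R\setminus\{0\}$.
\end{Theorem}

\begin{remark}
By the implicit function theorem, (\ref{hyp}) is a $C^1$-open condition on $V(t,x,y)$. It involves no smallness. Taking products of $\CN$ with flat tori, one obtains real analytic, time periodic examples in every dimension $d\ge4$.
\end{remark}

\subsection{Arbitrary manifolds of dimension at least three}

If the potential is not required to be periodic, the topology of $\CN$ is not needed.

\begin{Theorem}\label{main2}{\bf (Maximal growth on every manifold)}
Let $M$ be a closed manifold of dimension $d\ge3$, let $n\in\N$ and $\eta>0$. There exist a smooth metric $g$ on $M$ and $V\in C_b^\infty(\R\times M,\R)$, with $\|V\|_{C^n}\le\eta$, such that Eq. (\ref{eq}) has maximal growth. If $M=\T^d$, one can require in addition that $\|g-g_{\rm flat}\|_{C^n}\le\eta$.
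\end{Theorem}

\begin{remark}
In dimension one, (\ref{teps}) holds for every metric by \cite{Bou99b}. We do not know whether (\ref{teps}) can fail on a surface, nor whether Theorem \ref{main2} holds with a time periodic potential. The metrics in both theorems are special, and nothing is claimed for generic metrics.
\end{remark}

\subsection{Strategy of proof}

A smooth potential essentially couples only states whose energies differ by a bounded amount. Maximal growth therefore calls for an infinite ladder of states, with bounded steps in energy and with couplings that do not decay. The two theorems use different ladders.

\begin{enumerate}
\item[1)] On an invariant subspace, the Laplacian of $\CN$ is a magnetic operator on a cylinder with a linearly growing field, of the type studied by Montgomery \cite{Mon95}. In a frame moving at speed $2$, it becomes a Pauli operator and factorizes as in Aharonov-Casher \cite{AC79}. Its lowest Landau level has the energies $2k+\frac12$ up to negligible errors, and the function $e^{-\ii y}$ acts on it asymptotically as the shift $k\mapsto k+1$. Thus the QHO example of \cite{Del14,Mas19} is realized by a true potential. We construct approximate Floquet solutions to all orders, and control their size by conservation of the probability flux. The classical picture resembles the acceleration of a charge by a wave in a magnetic field \cite{KD83}.

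\item[2)] For Theorem \ref{main2}, we use an integrable model whose energy surface contains a straight segment. Such segments are the classical obstruction to steepness \cite{Nek77}. The tangent planes at the two ends of our segment are different. We push a wave packet along the segment, move it to a parallel lattice line, push it back and move it again. A round trip at frequency $j$ takes a time of order $j$ and leads to frequency $j+1$. The changes of line use resonant two-level pulses, a standard tool of quantum control (see, e.g., \cite{CMSB09}).
\end{enumerate}
No hyperbolicity is used, in contrast with the known constructions of classical orbits with growing energy for forced geodesic flows \cite{BT99,DLS00}.

\subsection{Index of notations}

\begin{enumerate}
\item $D_x=-\ii\partial_x$, $\la t\ra=(1+t^2)^{1/2}$, $\la f,f'\ra=\int f\overline{f'}$, and $\|f\|_s=\|(1-\Delta_g)^{s/2}f\|_{L^2}$ for $s\in\R$. A norm without subscript is an $L^2$, $\ell^2$ or operator norm. The $C^n$-norms refer to a fixed atlas and include time derivatives.
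\item $U(t,t')$ is the propagator of Eq. (\ref{eq}).
\item $a\lesssim b$ means $a\le Cb$, with $C$ independent of the large parameters $t$, $j$, $k$. We write $a\simeq b$ if $a\lesssim b\lesssim a$. The symbol $O(k^{-\infty})$ means $O(k^{-N})$ for every $N$.
\end{enumerate}

\subsection{Plan of the paper}

Section \ref{sec2} proves (\ref{univ}) and reduces maximal growth to the construction of one approximate solution. Theorem \ref{main1} is proved in Section \ref{sec3}. Section \ref{sec4} studies the integrable model, and Section \ref{sec5} deduces Theorem \ref{main2}. These two sections are independent of Section \ref{sec3}.

\section{Preliminaries}\label{sec2}

\subsection{The universal upper bound}

Estimates of the following type are well known (see \cite{MR17}).

\begin{lemma}\label{upper}
For $s\ge0$, we have $\|U(t,t')f\|_s\lesssim\|f\|_s+|t-t'|^{\frac s2}\|f\|$.
\end{lemma}

\proof Let $f$ be smooth, and put $\psi(t)=U(t,t')f$ and $\psi^{(n)}=\partial_t^n\psi$. The difference $\ii^n\psi^{(n)}-(-\Delta_g)^n\psi$ is obtained from $\psi$ by a differential operator of order at most $2n-2$ with bounded coefficients. Hence $\sum_{m\le n}\|\psi^{(m)}\|\simeq\|\psi\|_{2n}$.

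Now $\psi^{(n)}$ solves Eq. (\ref{eq}) with the source $\sum_{m<n}\binom nm(\partial_t^{n-m}V)\psi^{(m)}$. By induction, with $\tau=\la t-t'\ra$,
$$\|\psi^{(n)}(t)\|\lesssim\sum_{m\le n}\tau^{n-m}\|f\|_{2m}.$$
So $\|(\tau-\Delta_g)^{s/2}\psi(t)\|\lesssim\|(\tau-\Delta_g)^{s/2}f\|$ for $s=2n$. By interpolation, this holds for all $s\ge0$. \qed

\subsection{A criterion for maximal growth}

\begin{lemma}\label{crit}
Let $t_j\simeq j^\beta$, with $\beta\ge1$, be increasing times such that $t_{j+1}/t_j\to1$. Suppose that $w_j\in C^\infty(M)$ satisfy
\begin{itemize}
\item[(a)] $\|U(t_{j+1},t_j)w_j-w_{j+1}\|=O(j^{-\infty})$;
\item[(b)] for each $s>0$, $\|w_j\|_s$ grows at most polynomially in $j$, and $\|w_j\|_{-s}\lesssim t_j^{-s/2}$;
\item[(c)] $\|w_j\|$ does not tend to $0$.
\end{itemize}
Then Eq. (\ref{eq}) has maximal growth, and the function $\psi_*$ of Definition \ref{def} can be chosen such that
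\begin{equation}\label{neg}
\|U(t_j,0)\psi_*\|_{-s}\lesssim t_j^{-\frac s2},\qquad\forall\ s>0 .
\end{equation}
\end{lemma}

\proof Put $f_j=U(0,t_j)w_j$. By (a), $\|f_{j+1}-f_j\|=O(j^{-\infty})$. By (b) and Lemma \ref{upper}, every norm $\|f_j\|_s$ grows at most polynomially. By interpolation, $f_j$ converges in $C^\infty(M)$ to some $\psi_*$, and $\psi_*\neq0$ by (c). Since $\|U(t_j,0)\psi_*-w_j\|=O(j^{-\infty})$, (\ref{neg}) follows from (b).

If $\psi$ is a solution with $\psi(0)\in H^s$, then
$$|\la\psi(0),\psi_*\ra|=|\la\psi(t_j),U(t_j,0)\psi_*\ra|\lesssim t_j^{-\frac s2}\|\psi(t_j)\|_s .$$
For $t\in[t_j,t_{j+1}]$, Lemma \ref{upper} gives $\|\psi(t_j)\|_s\lesssim\|\psi(t)\|_s+o(t_j^{s/2})$. This proves the lower bound for large $t$. For bounded $t$, it follows from conservation of the $L^2$-norm. The upper bound is (\ref{univ}). \qed

\section{The hidden harmonic oscillator -- Proof of Theorem \ref{main1}}\label{sec3}

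\subsection{Reduction to a cylinder}

The Riemannian volume of $\CN$ is $dx\,dy\,dz\,dv$, and the fields (\ref{frame}) are divergence free. Hence $\Delta_g=\sum X_i^2$. For $f\in C_c^\infty(\R\times\T)$, define
$$\CZ f:=\frac1{2\pi}\sum_{n\in\Z}\left(f(x,y)e^{\ii v}\right)\circ F^n\in C^\infty(\CN).$$
The $n$-th term depends on $z$ only through the factor $e^{\ii nz}$. So the terms are orthogonal, and $\CZ$ extends to an isometry from $L^2(\R\times\T)$ into $L^2(\CN)$. It commutes with multiplication by $V(t,x,y)$, and by (\ref{frame}),
$$-\Delta_g\CZ=\CZ H,\qquad H:=D_x^2+(D_y+A(x))^2+x^2+1,\qquad A(x):=\frac{x(x+1)}2 .$$
Since $H$ is essentially self-adjoint on $C_c^\infty$, we have $\|\CZ f\|_s=\|(1+H)^{s/2}f\|$ for all $s\in\R$. It is thus enough to work on the cylinder.

On functions $f(x)e^{-\ii ky}$, $k\in\Z$, the operator $H$ acts as $H_k=D_x^2+(A-k)^2+x^2+1$. Using $2A=x^2+x$ and $A'=x+\frac12$, we find the key identity
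\begin{equation}\label{pauli}
H_k=2k+\frac12+L_k,\qquad L_k:=D_x^2+(A+1-k)^2-A'=(\partial_x+A+1-k)^*(\partial_x+A+1-k)\ge0 .
\end{equation}
For real $k\ge2$, let $x_k>0$ be the root of $A(x_k)=k-1$, and put
$$h_k:=A'(x_k)^{-\frac12}=\left(2k-\tfrac74\right)^{-\frac14}.$$
In the variable $\xi=(x-x_k)/h$, with $h=h_k$, we have
\begin{equation}\label{Lk}
L_k=h^{-2}\CL+h(\xi^3-\xi)+\frac{h^4\xi^4}4,\qquad\CL:=D_\xi^2+\xi^2-1 .
\end{equation}
The kernel of $\CL$ is spanned by $\varphi=\pi^{-1/4}e^{-\xi^2/2}$, and $\CL$ is invertible on $\CS(\R)\cap\varphi^\perp$. We also record that, for $h=h_k$,
\begin{equation}\label{shift}
h_{k+r}=h(1+2rh^4)^{-\frac14},\qquad x_{k+r}=x_k+h^{-2}\left((1+2rh^4)^{\frac12}-1\right).
\end{equation}

\subsection{Approximate Floquet solutions}

Write the potential in the moving frame:
$$\tilde V(t,x,y):=V(t,x,y-2t)=\sum_{r\in\Z}V_r(t,x)e^{\ii ry}.$$
The coefficients $V_r=\overline{V_{-r}}$ are periodic in $(t,x)$ and decay rapidly in $r$, together with their derivatives. By (\ref{pauli}), a formal sum
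$$e^{-\ii(\mu+\frac12)t}\sum_k e^{-\ii k(y+2t)}\psi_k(t,x)$$
solves the equation on the cylinder if and only if all the quantities
\begin{equation}\label{res}
\rho_k:=(D_t+L_k-\mu)\psi_k+\sum_{r\in\Z}V_r\,\psi_{k+r}
\end{equation}
vanish.

By (\ref{hyp}) and the implicit function theorem, there are a compact interval $\CI$, of length in $]0,2[$, and a smooth real function $\sigma_0(X,\mu)$ on $(\R/\Z)\times\CI$ such that
\begin{equation}\label{sigma0}
\Vav(X,\sigma_0)=\mu,\qquad\partial_\mu\sigma_0=\frac1{\partial_y\Vav(X,\sigma_0)}>0 .
\end{equation}

\begin{Proposition}\label{wkb}
There are functions $\psi_k(t,x,\mu)$, $\mu\in\CI$, equal to $0$ for $k<2$ and given for $k\ge2$ by
\begin{equation}\label{ansatz}
\psi_k=e^{\ii S(k,\mu)}\,h_k^{-\frac12}\,\phi\left(h_k,x_k,t,\mu,\frac{x-x_k}{h_k}\right),
\end{equation}
with the following properties, uniformly in $(t,\mu)$.
\begin{itemize}
\item[(i)] $\phi(h,X,t,\mu,\cdot)$ is a smooth map from $[0,1]\times(\R/\Z)\times(\R/\pi\Z)\times\CI$ to $\CS(\R)$. Its $L^2$-norm is $1$ at $h=0$.
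\item[(ii)] $|e^{\ii S}|\simeq1$ and $|\partial_\mu^nS|\lesssim k$ for $n\ge1$. For large $k$, ${\rm Re}\,\partial_\mu S\simeq k$.
\item[(iii)] $\|\partial_\mu^n\rho_k\|_{L^2(\R)}=O(\la k\ra^{-\infty})$ for $k\in\Z$ and every $n\geq0$.
\end{itemize}
\end{Proposition}

\proof We look for
$$S(k,\mu)=\int_2^k\sigma(h_{k'},x_{k'},\mu)\,dk',\qquad\sigma\sim\sum_{j\ge0}h^j\sigma_j(X,\mu),\qquad\phi\sim\sum_{j\ge0}h^j\phi_j(X,t,\mu,\xi),$$
where $\sigma_0$ is given by (\ref{sigma0}). The $\sigma_j$, $j\ge1$, are $1$-periodic in $X$ and are allowed to be complex. For this reason we first truncate the sum in (\ref{res}). Call two integers $p,q\geq2$ {\it close} if $|p-q|\le\min(p,q)^{1/8}$. Let $\rho_k^\flat$ be defined as $\rho_k$, with the sum restricted to those $r$ for which $k$ and $k+r$ are close.

\smallskip
\noindent$\bullet$ {\bf Formal solution.}
Put $h=h_k$, $X=x_k$ and $x=X+h\xi$. If $k$ and $k+r$ are close, then $|r|\le h^{-1/2}$, and (\ref{shift}) gives
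\begin{equation}\label{incr}
\frac{x-x_{k+r}}{h_{k+r}}=\xi-rh+O\left(|r|h^4\la\xi\ra\right),\qquad S(k+r)-S(k)=r\sigma(h,X,\mu)+O(r^2h^2).
\end{equation}
Both quantities have full Taylor expansions in $h$, whose coefficients are polynomials in $r$. It follows that $e^{-\ii S(k)}h^{1/2}\psi_{k+r}$ is $e^{\ii r\sigma_0}$ times an asymptotic series in $h$ with values in $\CS(\R_\xi)$. The coefficients of this series are polynomials in $r$, and its remainders are bounded polynomially in $r$. The function $\sigma_j$, $j\geq1$, first appears at order $h^j$, in the term $\ii r\sigma_j\phi_0$.

We multiply by $V_r(t,X+h\xi)$, expand in $h\xi$, and sum over $r$. Since $V_r$ decays rapidly, the truncation does not affect any coefficient of the resulting series. Together with (\ref{Lk}), this shows that the coefficient of $h^j$ in $e^{-\ii S(k)}h^{1/2}\rho^\flat_k$ vanishes if and only if
\begin{equation}\label{hier}
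\CL\phi_{j+2}+\left(D_t+\tilde V(t,X,\sigma_0)-\mu\right)\phi_j+{\bf 1}_{j\ge1}\,\sigma_j\,\partial_y\tilde V(t,X,\sigma_0)\,\phi_0=F_j,\qquad j\ge-2 .
\end{equation}
Here $\phi_{-2}=\phi_{-1}=0$, and $F_j=0$ for $j\le0$. For $j\geq 1$, $F_j$ is a smooth $\CS(\R)$-valued function, periodic in $(X,t)$, determined by $\sigma_0,\dots,\sigma_{j-1}$ and $\phi_0,\dots,\phi_{j-1}$.

By (\ref{sigma0}), the real function $\beta=\int_0^t(\tilde V(t',X,\sigma_0)-\mu)\,dt'$ is $\pi$-periodic in $t$. Take
$$\phi_0=e^{-\ii\beta}\varphi,\qquad\phi_j=c_j(X,t,\mu)\phi_0+\phi_j^\perp,\qquad \phi_j^\perp\perp\varphi,\qquad\phi_1^\perp=\phi_2^\perp=0 .$$
Then (\ref{hier}) holds for $j\le0$. For $j\ge1$, its component along $\phi_0$ is
$$D_tc_j+\sigma_j\,\partial_y\tilde V(t,X,\sigma_0)=\la F_j,\phi_0\ra .$$
The time average of $\partial_y\tilde V(t,X,\sigma_0)$ is $\partial_y\Vav(X,\sigma_0)\neq0$. So there is a unique $\sigma_j(X,\mu)$ for which this equation has a $\pi$-periodic solution $c_j$. The component of (\ref{hier}) orthogonal to $\varphi$ then determines $\phi_{j+2}^\perp$.

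By Borel's lemma, we choose smooth $\sigma$ and $\phi$ with these Taylor series at $h=0$. Then (i) holds, and
\begin{equation}\label{flat}
\|\rho_k^\flat\|=|e^{\ii S(k)}|\,O(k^{-\infty}).
\end{equation}

\smallskip
\noindent$\bullet$ {\bf Conservation of the flux.}
It remains to exclude that $|e^{\ii S(k)}|$ tends to $0$ or to $\infty$. Define the flux across the level $k$ by
$$\CF_k:=-\frac2\pi\,{\rm Im}\int_0^\pi\sum_{\substack{p\le k<q\\ p,q\ {\rm close}}}\la V_{q-p}\psi_q,\psi_p\ra\,dt .$$
The operator $D_t+L_k+V_0-\mu$ is symmetric on $\pi$-periodic functions, and $V_{-r}=\overline{V_r}$. Hence, by (\ref{flat}),
\begin{equation}\label{flux1}
\CF_k-\CF_{k-1}=-\frac2\pi\,{\rm Im}\int_0^\pi\la\rho_k^\flat,\psi_k\ra\,dt=|e^{\ii S(k)}|^2\,O(k^{-\infty}).
\end{equation}
On the other hand, there are $r$ pairs $p\le k<q$ with $q-p=r$. For those which are close, (\ref{incr}) gives
$$\la V_r\psi_q,\psi_p\ra=|e^{\ii S(k)}|^2\left(V_r(t,x_k)e^{\ii r\sigma_0}+O(h_kr^{-3})\right).$$
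Summing over $r>0$ and averaging in $t$, we obtain
\begin{equation}\label{flux2}
\CF_k=|e^{\ii S(k)}|^2\left(\partial_y\Vav(x_k,\sigma_0)+O(h_k)\right).
\end{equation}
By (\ref{flux1}) and (\ref{flux2}), for large $k$ we have $\CF_k>0$ and $\CF_{k-1}/\CF_k=1+O(k^{-\infty})$, uniformly in $\mu$. Therefore $\CF_k\simeq1$, and $|e^{\ii S}|\simeq1$ by (\ref{flux2}).

The other assertions of (ii) follow from the definition of $S$ and (\ref{sigma0}), because
$$\partial_\mu S=\int_2^k\partial_\mu\sigma_0(x_{k'},\mu)\,dk'+O(k^{\frac34}).$$
We now know that $\|\psi_k\|$ is bounded. So the terms omitted from $\rho_k^\flat$ are $O(k^{-\infty})$, and $\|\rho_k\|=O(\la k\ra^{-\infty})$ for all $k\in\Z$. Finally, each $\|\partial_\mu^n\rho_k\|$ grows at most polynomially in $k$, and (iii) follows by interpolation in $\mu$. \qed

\subsection{The wave packet}

Fix a non-zero smooth function $\alpha$ supported in the interior of $\CI$, and define
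$$w(t,x,y):=e^{-\frac{\ii t}2}\sum_{k\ge2}e^{-\ii k(y+2t)}u_k(t,x),\qquad u_k(t,x):=\int\alpha(\mu)e^{-\ii\mu t}\psi_k(t,x,\mu)\,d\mu .$$
By (\ref{pauli}), (\ref{Lk}) and Proposition \ref{wkb}, $\|H_k^nu_k\|\lesssim k^n$ for every $n\ge0$. By (ii), there is $C>1$ such that $|\partial_\mu S-t|\gtrsim k+|t|$ whenever $k+|t|$ is large and $t\notin[k/C,Ck]$. Repeated integration by parts in $\mu$ gives
\begin{equation}\label{loc}
\|H_k^nu_k(t)\|+\|\partial_tu_k(t)\|=O\left((k+|t|)^{-\infty}\right),\qquad t\notin[k/C,Ck].
\end{equation}
In particular, $w(t)$ belongs to the domain of every power of $H$, with norms growing polynomially in $t$.

We check the assumptions of Lemma \ref{crit} for $t_j=\pi j$ and $w_j=\CZ w(t_j)$. First,
$$(D_t+H+V)w=e^{-\frac{\ii t}2}\sum_{k\in\Z}e^{-\ii k(y+2t)}\int\alpha(\mu)e^{-\ii\mu t}\rho_k\,d\mu .$$
By (iii) and integration by parts in $\mu$, this is $O(t^{-\infty})$ in $L^2$. So (a) holds, and $\|w(t)\|$ has a finite limit as $t\to+\infty$.

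Second, $H_k\ge2k$ by (\ref{pauli}). With (\ref{loc}), this gives $\|(1+H)^{-s/2}w(t)\|\lesssim t^{-s/2}$. So (b) holds.

Third, expand $\psi_k$ in a Fourier series in $t$. Its frequencies belong to $2\Z$, and $\CI$ is shorter than $2$. Plancherel's theorem therefore gives
$$\int_\R\|u_k(t)\|^2dt=2\int\!\!\int_0^\pi|\alpha(\mu)|^2\|\psi_k(t,\cdot,\mu)\|^2\,dt\,d\mu\gtrsim1$$
for large $k$, by (i) and (ii). Summing over $K\le k\le2K$ and using (\ref{loc}), we get
$$\int_{K/C}^{2CK}\|w(t)\|^2dt\gtrsim K$$
for large $K$. Hence the limit of $\|w(t)\|$ is positive, which is (c).

By Lemma \ref{crit}, Eq. (\ref{eq}) has maximal growth. The Floquet operator is $U(\pi,0)$, and $U(\pi,0)^j=U(t_j,0)$. Since $\psi_*$ is smooth, (\ref{neg}) gives
$$\la U(\pi,0)^j\psi_*,\psi_*\ra=O(j^{-\infty}).$$
So the spectral measure of $\psi_*$ has a smooth non-zero density, which is positive on some arc.

Finally, if $V=\varepsilon\cos(y+2t)$, then $\Vav=\varepsilon\cos y$, and (\ref{hyp}) holds with $\gamma=-\frac\pi2\,{\rm sign}\,\varepsilon$. Theorem \ref{main1} is proved. \qed

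\section{Transfer of energy along a null segment}\label{sec4}

\subsection{The integrable model}

On $\Sph^2\times\T$, with latitude $\theta$, longitude $\phi$ and $z\in\T$, consider
$$P:=-\Delta_{\Sph^2}+\frac9{25}\partial_\phi^2-\partial_z^2 .$$
Let $Y_J^m$ be the usual spherical harmonics. The functions $e_k=(2\pi)^{-1/2}Y_J^me^{\ii lz}$, with $k=(J,m,l)$, form an orthonormal basis of eigenfunctions of $P$. The eigenvalues are
$$E(k)=Q(k)+J,\qquad Q(k):=J^2-\frac9{25}m^2+l^2 .$$
Let $B$ be the symmetric bilinear form associated with $Q$, and let ${\bf e}=(1,0,0)$.

Fix an integer $\nu\ge1$ and numbers $\cos\frac1{16\nu}<c_1<c_2<1$. Put
$$\Gamma:=(20\nu\Z)^3,\qquad\CC:=\{(J,m,l):\ c_1J\le m\le c_2J,\ |l|\le J\}.$$
All the states used below are combinations of $e_k$ with $k\in\CC\cap(\Gamma+\Z{\bf e})$. On this set, $E(k)$ is an integer.

Choose distinct rationals $m_1,m_2\in\,]c_1,c_2[$, and let $p_i=(1,m_i,\frac35m_i)$ and $\ell=p_2-p_1$. The segment $[p_1,p_2]$ lies in the interior of $\CC$, and
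\begin{equation}\label{null}
Q(\ell)=0,\qquad B(p_1,\ell)=B(p_2,\ell)=0,\qquad \ell=(0,\ast,\ast).
\end{equation}
The rational planes $\{B(p_1,\cdot)=0\}$ and $\{B(p_2,\cdot)=0\}$ are distinct. So we can write
\begin{equation}\label{split}
p_1=q_1+q_2,\qquad B(p_1,q_1)=B(p_2,q_2)=0,
\end{equation}
with rational vectors $q_1,q_2$. Then
\begin{equation}\label{nondeg}
B(q_1,\ell)=B(q_1+q_2,p_2)=Q(p_1)\ne0,\qquad B(q_2,\ell)=-Q(p_1)\neq0 .
\end{equation}
Multiplying $p_1,p_2,q_1,q_2,\ell$ by one large integer, we assume from now on that they belong to $\Gamma$.

\subsection{Matrix elements}

\begin{lemma}\label{elements}
For each $q\in\Gamma\setminus\{0\}$, there is a smooth function $f_q$ on $\Sph^2\times\T$, with $|f_q|\le1$ and $\|f_q\|_{C^n}\le C_n|q|^{2n}$, such that for $k\in\CC\cap\Z^3$ with $|k|\ge C|q|^5$,
$$f_q\,e_k=\sum_{|\delta|\le C|q|^2}a_{q,\delta}(k)\,e_{k+q+\delta{\bf e}},\qquad|a_{q,0}(k)|\ge\frac1{C|q|}.$$
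The $a_{q,\delta}$ are real. They extend to real $k$, with the same lower bound and with $|\partial_k^\beta a_{q,\delta}|\le C_{q,\beta}|k|^{-|\beta|}$. The constants $C$ and $C_n$ do not depend on $q$.
\end{lemma}

\proof Let $\omega=\cos\theta\,e^{\ii\phi}$. We use the classical formula
\begin{equation}\label{CG}
\omega Y_J^m=-\sqrt{\frac{(J+m+1)(J+m+2)}{(2J+1)(2J+3)}}\,Y_{J+1}^{m+1}+\sqrt{\frac{(J-m)(J-m-1)}{(2J-1)(2J+1)}}\,Y_{J-1}^{m+1}
\end{equation}
and its adjoint. Write $q=(q_J,q_m,q_l)$ and assume that $q_m\ge0$; otherwise replace $\omega^{q_m}$ by $\bar\omega^{|q_m|}$ below. Put
$$f_q:=\omega^{q_m}|\omega|^{2n_q}e^{\ii q_lz},\qquad n_q:=n_0|q|^2,$$
where $n_0$ is a large integer. All the assertions except the lower bound follow from (\ref{CG}) and Leibniz's rule.

Freeze the two coefficients of (\ref{CG}) at the values $-\frac{1+c}2$ and $\frac{1-c}2$, where $c=m/J\in[c_1,c_2]$. In the variable $\alpha$ dual to $J$, the frozen operator has the symbol
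$$\zeta(\alpha)=-(c\cos\alpha+\ii\sin\alpha),\qquad c^2\le|\zeta|^2=1-(1-c^2)\cos^2\alpha\le1 .$$
There are $O(|q|^2)$ factors in $f_q$, and freezing changes each of them by $O(|q|^2/|k|)$ on the indices involved. The frozen factors have norm at most $1$. Hence
$$a_{q,0}(k)=\frac1{2\pi}\int_0^{2\pi}\zeta^{q_m}|\zeta|^{2n_q}e^{-\ii q_J\alpha}\,d\alpha+O\left(\frac{|q|^4}{|k|}\right).$$
As $q_m$ and $q_J$ are even, the integrand is $\pi$-periodic. Its phase has derivative $O(|q|)$. On $[0,\pi]$, its modulus has integral $\simeq n_q^{-1/2}$, and the first absolute moment of its modulus about $\frac\pi2$ is $O(n_q^{-1})$. So the modulus of the integral is at least $C^{-1}n_q^{-1/2}-C|q|n_q^{-1}$. This is $\gtrsim|q|^{-1}$ once $n_0$ is fixed large enough. \qed

\subsection{An averaging lemma}

The next lemma is a finite-order adiabatic expansion of a standard kind (compare \cite{Nen93}). Let $\CD$ be a real diagonal operator in an orthonormal basis. Let $\Pi$ be the projection onto the span of finitely many basis vectors on which $\CD=0$. Let $\CA(t)$ be symmetric, smooth and compactly supported in $]0,T[$, with $\|\partial_t^m\CA\|\le C_m\kappa^{m+1}$. Assume that $\CA$ links each basis vector to finitely many others.

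\begin{lemma}\label{avg}
Let $n\geq1$. Suppose that $|\CD|\ge\gamma\ge\kappa$ on all the basis vectors outside ${\rm Ran}\,\Pi$ that can be reached from ${\rm Ran}\,\Pi$ by at most $n$ links. Put $\CR=(1-\Pi)\CD^{-1}$ on these vectors, $\CR\,\Pi=0$, and
\begin{equation}\label{rec}
\CJ_0=\Pi,\qquad\CJ_{i+1}=\CR\Big(\ii\partial_t\CJ_i-\CA\CJ_i+\sum_{a=1}^i\CJ_a\CA\CJ_{i-a}\Big),\qquad\CJ=\sum_{i=0}^n\CJ_i,\qquad\CA_{\rm eff}=\Pi\CA\CJ .
\end{equation}
Then $\CJ=\Pi$ near $t=0$ and $t=T$, and $\|\CA_{\rm eff}-\Pi\CA\Pi\|\lesssim\kappa^2/\gamma$. Moreover,
$$\|\ii\partial_t\CJ+\CJ\CA_{\rm eff}-(\CD+\CA)\CJ\|\lesssim\kappa(\kappa/\gamma)^n .$$
\end{lemma}

\proof By induction, $\|\partial_t^m\CJ_i\|\lesssim\kappa^m(\kappa/\gamma)^i$. By (\ref{rec}), the last operator in the statement equals
$$\ii\partial_t\CJ_n-(1-\Pi)\CA\CJ_n+\sum_{\substack{1\le a\le n,\ 0\le b\le n\\ a+b\ge n}}\CJ_a\CA\CJ_b .\qquad\qed$$

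Thus, if $\ii\partial_tc=\CA_{\rm eff}\,c$, then $\CJ c$ solves $\ii\partial_tw=(\CD+\CA)w$ up to a small error.

\smallskip

In the rest of this section, $N\ge20$ is a fixed integer, $j\to\infty$, and $L:=j^{1/N}$. Implicit constants may depend on $N$.

\begin{Definition}\label{steer}
Let $V$ be a real smooth potential on $[0,T]\times\Sph^2\times\T$, vanishing near $t=0$ and $t=T$. It {\it steers} a unit vector $\psi$ to a unit vector $\psi'$ if there is a piecewise smooth continuous curve $w(t)$, in the span of the $e_k$ with $k\in\CC\cap(\Gamma+\Z{\bf e})$ and $|k|\simeq j$, such that $w(0)=\psi$ and, for some $\vartheta\in\R$,
$$\|w(T)-e^{\ii\vartheta}\psi'\|+\int_0^T\|(\ii\partial_t-P-V)w\|\,dt=O(j^{-N}).$$
\end{Definition}

By unitarity of the exact flow, such a curve satisfies $\|w(t)\|=1+O(j^{-N})$. For $k\in\Gamma$, let $\Sigma(k)$ be the set of unit vectors in the span of $\{e_{k+i\ell}:|i|\le L\}$.

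\subsection{Transport along the segment}

\begin{Proposition}\label{transport}
Let $\{p,p'\}=\{p_1,p_2\}$, $k_*\in\{0,q_2\}$ and $0<\varepsilon\le1$. For large $j$, there are $\psi\in\Sigma(jp+k_*)$, $\psi'\in\Sigma(jp'+k_*)$ and a potential $V$ which steers $\psi$ to $\psi'$ in time $T=j/\varepsilon$. It satisfies $\|V\|_{C^n}\le C_n\varepsilon$ for $n\le N$, with $C_n$ independent of $N$, $j$ and $\varepsilon$.
\end{Proposition}

\proof We treat $p=p_1$; in the other case replace $\ell$ by $-\ell$. Put $k_i=jp_1+k_*+i\ell$. By (\ref{null}),
$$\Omega:=E(k_{i+1})-E(k_i)=2B(k_*,\ell)$$
does not depend on $i$ or $j$.

\smallskip
\noindent$\bullet$ {\bf The potential.}
Fix a smooth odd $2\pi$-periodic function $\Phi_\infty$ which equals $\vartheta$ near $\vartheta=0$. Let $N'$ be a large integer, to be chosen in terms of $N$. Odd trigonometric polynomials are dense among smooth odd periodic functions, and prescribing a finite jet is a condition of finite codimension. So there is
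\begin{equation}\label{Phi}
\Phi(\vartheta)=2\sum_{r=1}^R\beta_r\sin r\vartheta,\qquad\Phi(\vartheta)=\vartheta+O(\vartheta^{N'}),\qquad\|\Phi-\Phi_\infty\|_{C^{2N+3}}\le1 .
\end{equation}
Let $I(t)=j\varrho(t/T)$, where $\varrho:[0,1]\to[0,1]$ is a fixed smooth function, equal to $0$ near $0$ and to $1$ near $1$. Write $a_r(i)=a_{r\ell,0}(k_i)$, also for real $i$, and put
$$V:=\ii\,\dot I(t)\sum_{r=1}^R\frac{\beta_r}{a_r(I(t))}\left(e^{-\ii r\Omega t}f_{r\ell}-e^{\ii r\Omega t}\,\overline{f_{r\ell}}\right).$$
This potential is real. We have $|\dot I|\le C\varepsilon$, and any time derivative falling on $\dot I/a_r(I)$ gains a factor $O(j^{-1})$. By Lemma \ref{elements}, for large $j$,
$$\|V\|_{C^n}\le C_n\varepsilon\Big(1+\sum_r|\beta_r|r^{2n+1}\Big).$$
By (\ref{Phi}), the last sum is bounded independently of $N$ for $n\le N$.

\smallskip
\noindent$\bullet$ {\bf The effective equation.}
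The span of the vectors $e_{k_i+\delta{\bf e}}$ is invariant. Multiply the coefficient of $e_{k_i+\delta{\bf e}}$ by $e^{\ii E(k_i)t}$. The equation becomes $\ii\partial_tw=(\CD+\CA)w$, where $\CA$ is $V$ without the factors $e^{\pm\ii r\Omega t}$, and
$$\CD=\delta(2J+\delta+1)\quad\text{on } e_{k_i+\delta{\bf e}} .$$
Here $J\simeq j$ is the first coordinate of $k_i$, which does not depend on $i$ by (\ref{null}).

Let $\Pi$ be the projection onto the $e_{k_i}$ with $i/j\in[-3\epsilon_0,1+3\epsilon_0]$, where $\epsilon_0>0$ is so small that these indices lie well inside $\CC$. On the line $\delta=0$ we use (\ref{rec}) with $\CR=0$. Since every term of (\ref{rec}) has bounded range, Lemma \ref{avg} applies to vectors supported in $i/j\in[-2\epsilon_0,1+2\epsilon_0]$, with $\kappa=1$, $\gamma\simeq j$ and $n=N+1$. There the equation $\ii\partial_tc=\CA_{\rm eff}\,c$ reads $\partial_tc=\CG c$, where
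\begin{equation}\label{G}
(\CG c)_i=\dot I\sum_{r=1}^R\beta_r\left(\alpha_r(i-r)\,c_{i-r}-\alpha_r(i)\,c_{i+r}\right)+\frac1j\sum_{|r|\le R'}\alpha'_r(i)\,c_{i+r},\qquad\alpha_r(i):=\frac{a_r(i)}{a_r(I)} .
\end{equation}
The number $R'$ is bounded. By (\ref{rec}), the $j^{-1}\alpha_r'$ are finite sums of products of matrix elements of $\CA$, of their time derivatives, and of at least one factor $\CD^{-1}$. So, with $(\nabla c)_i=c_{i+1}-c_i$,
\begin{equation}\label{symb}
|\nabla^b\alpha_r|+|\nabla^b\alpha_r'|\lesssim j^{-b},\qquad|\alpha_r(i)-1|\lesssim\frac{|i-I|}j .
\end{equation}
We multiply $\alpha_r$ and $\alpha'_r$ by a smooth function of $i/j$, equal to $1$ on $[-\epsilon_0,1+\epsilon_0]$ and supported in $]-2\epsilon_0,1+2\epsilon_0[$. This preserves (\ref{symb}) and defines $\CG$ on $\ell^2(\Z)$. The first sum in (\ref{G}) is antisymmetric, so $\|\CG+\CG^*\|\lesssim j^{-1}$.

\smallskip
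\noindent$\bullet$ {\bf The packet does not spread.}
Let $W=L^{1/2}$. Let $c$ solve $\partial_tc=\CG c$, with $c_i(0)$ a normalized multiple of $\chi(i/W)$ for a fixed non-zero $\chi\in C_c^\infty(]-1,1[)$. It remains supported in $|i|\le2j$.

By (\ref{G}) and (\ref{symb}), $\CG$ is a finite sum of operators of two types: a shift composed with $\nabla$ and multiplied by a coefficient obeying the first bound in (\ref{symb}), or $j^{-1}$ times a shift multiplied by such a coefficient. Hence
$$\|[\nabla^b,\CG]c\|\lesssim\sum_{b'\le b}j^{-1-(b-b')}\|\nabla^{b'}c\| .$$
Since $W\le j$ and $T=j/\varepsilon$, Gr\"onwall's inequality gives
\begin{equation}\label{reg}
\|\nabla^bc(t)\|\lesssim W^{-b},\qquad 0\le t\le T,\quad b\geq0 .
\end{equation}

Next, let $\omega=1+((i-I)/W)^a$, with $a=2N^2+4N$. Write $\CG=\CG_0+\CG_1$, where $\CG_0$ is the constant coefficient operator obtained from (\ref{G}) by setting $\alpha_r=1$ and $\alpha_r'=0$. Then
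$$\partial_t(\omega c)=\CG(\omega c)-[\CG_1,\omega]c+\left(\dot\omega-[\CG_0,\omega]\right)c .$$
The coefficients of $\CG_1$ are $O(\la i-I\ra/j)$, and $|\nabla\omega|\lesssim\omega/\la i-I\ra$. Hence $\|[\CG_1,\omega]c\|\lesssim j^{-1}\|\omega c\|$.

The operator $\CG_0$ is the Fourier multiplier $-\ii\dot I\Phi(\vartheta)$, and $\dot\omega=-\dot I\partial_i\omega$. By Taylor's formula for the polynomial $\omega$, the operator $\dot\omega-[\CG_0,\omega]$ is a sum of products of derivatives of $\omega$ with the multipliers $\Phi'-1,\Phi'',\dots,\Phi^{(a)}$. By (\ref{Phi}), these multipliers vanish at $\vartheta=0$ to order at least $N'-a$. So (\ref{reg}) gives
$$\left\|\left(\dot\omega-[\CG_0,\omega]\right)c\right\|\lesssim j^a\,W^{-(N'-a)}\le j^{-1},$$
provided that $N'\ge a+2N(a+1)$. By Gr\"onwall's inequality, $\|\omega c(t)\|\lesssim1$ on $[0,T]$.

It follows that the part of $c(t)$ outside $|i-I(t)|\le L=W^2$ has norm $O(W^{-a})=O(j^{-N-2})$. In particular, the cut-off of the coefficients produces an error $O(j^{-N-2})$. By Lemma \ref{avg}, $\CJ c$ solves the equation up to $O(j^{-N-1})$. Returning to the original frame, we obtain the curve required by Definition \ref{steer}. We take for $\psi'$ the normalized restriction of its final value to $|i-j|\le L$. \qed

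\subsection{Change of line at the ends of the segment}

\begin{Proposition}\label{turn}
Let $p\in\{p_1,p_2\}$, and let $k_*,k_*'\in\Gamma$ be fixed vectors with $B(p,k_*-k_*')=0$. For large $j$, every $\psi\in\Sigma(jp+k_*)$ can be steered to every $\psi'\in\Sigma(jp+k_*')$ in time $O(j^{3/4})$. The potential satisfies
$$\|V\|_{C^n}\le C_n\,j^{-\frac12+\frac{2n+1}N},$$
with $C_n$ independent of $N$ and $j$.
\end{Proposition}

\proof By (\ref{split}) and (\ref{nondeg}), we can fix $\bar q\in\Gamma$ such that $B(p,\bar q)=0$ and
$$b:=B(\bar q,\ell)\ne0,\qquad B(\bar q+k_*-k_*',\ell)\ne0 .$$
Put $k_i=jp+k_*+i\ell$, $R=\lceil4L\rceil$ and $\hat k=k_R+\bar q$. We shall empty the sites $k_i$, $|i|\le L$, one after the other, into the single site $\hat k$.

Fix $i$, and let $q=\hat k-k_i=\bar q+(R-i)\ell$ and $\Omega=E(\hat k)-E(k_i)$. Since $B(p,q)=0$, we have $|q|+|\Omega|\le CL$. Moreover, for large $j$,
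\begin{equation}\label{Qq}
|Q(q)|=|Q(\bar q)+2b(R-i)|>4|b|L .
\end{equation}
Let $T_0=j^{1/2}$, and fix $\chi\in C_c^\infty(]0,1[)$ with integral $1$. For $\zeta\in\C$ with $|\zeta|\le\frac\pi2$, consider the pulse
$$V_\zeta:=\frac{\chi(t/T_0)}{T_0\,a_{q,0}(k_i)}\left(\zeta e^{-\ii\Omega t}f_q+\bar\zeta e^{\ii\Omega t}\,\overline{f_q}\right),\qquad 0\le t\le T_0 .$$
By Lemma \ref{elements}, it satisfies the stated bounds.

For each $|i'|\le L$, the span of the vectors $e_{k_{i'}+rq+\delta{\bf e}}$, with $r,\delta\in\Z$, is invariant. Multiply the coefficient of such a vector by $e^{\ii(E(k_{i'})+r\Omega)t}$. The equation takes the form $\ii\partial_tw=(\CD+\CA)w$, where $\CA$ is $V_\zeta$ without the factors $e^{\pm\ii\Omega t}$. It satisfies the bounds of Lemma \ref{avg} with $\kappa=L/T_0$. The operator $\CD$ has the integer entries
$$r\left((r-1)Q(q)+2b(i'-i)\right)+\delta(2J+\delta+1),$$
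where $J$ is the first coordinate of $k_{i'}+rq$.

A bounded number of links only reaches $r=O(1)$ and $\delta=O(L^2)$. In this range, $|\CD|\gtrsim j$ if $\delta\ne0$. If $\delta=0$, then by (\ref{Qq}) $\CD$ vanishes only when $r=0$, or when $r=1$ and $i'=i$. So Lemma \ref{avg} applies with $\gamma=1$, and with $n$ as large as we wish. Note that $T_0\kappa^2=L^2/T_0\to0$.
\begin{itemize}
\item For $i'\ne i$, the range of $\Pi$ is spanned by $e_{k_{i'}}$. At the end of the pulse, the approximate solution has only been multiplied by a scalar.
\item For $i'=i$, the range of $\Pi$ is spanned by $e_{k_i}$ and $e_{\hat k}$. The propagator of $\CA_{\rm eff}$ over $[0,T_0]$ is continuous in $\zeta$ and equals
$$\exp\left(-\ii\begin{pmatrix}0&\bar\zeta\\ \zeta&0\end{pmatrix}\right)+o(1),$$
uniformly in $\zeta$.
\end{itemize}

Let $(u,\hat u)$ be the current coefficients of $e_{k_i}$ and $e_{\hat k}$. If both vanish, there is nothing to do. Otherwise we normalize them by $|u|^2+|\hat u|^2=1$. After the pulse, the first coefficient is, up to a phase independent of $\zeta$,
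\begin{equation}\label{first}
u\cos|\zeta|-\ii\,\hat u\,\frac{\bar\zeta}{|\zeta|}\sin|\zeta|+o(1).
\end{equation}
We apply two pulses. For the first one, we choose $\zeta$ so that the main term of (\ref{first}) vanishes. Afterwards $|\hat u|\ge\frac12$. For the second one, (\ref{first}) is then a continuous function on the disk $|\zeta|\le\frac\pi2$, whose winding number on the boundary is $-1$. We choose $\zeta$ so that it vanishes exactly.

After $O(L)$ pulses, the approximate solution is a multiple of $e_{\hat k}$. The elapsed time is $O(LT_0)=O(j^{3/4})$, and the accumulated error is $O(j^{-N})$ if $n$ is large enough.

The same construction works backward in time from $\psi'$, with $\bar q$ replaced by $\bar q+k_*-k_*'$. It leads to a multiple of the same $e_{\hat k}$. Both multiples have modulus $1+O(j^{-N})$. Multiplying the second curve by a scalar and joining the two curves completes the proof. \qed

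\section{Growth on an arbitrary manifold -- Proof of Theorem \ref{main2}}\label{sec5}

\subsection{One round trip}

Fix $\varepsilon\in\,]0,1]$ and $N\ge20$. For large $j$, we use Propositions \ref{turn} and \ref{transport} alternately:
$$e_{jp_1}\ \longrightarrow\ \Sigma(jp_1)\ \Longrightarrow\ \Sigma(jp_2)\ \longrightarrow\ \Sigma(jp_2+q_2)\ \Longrightarrow\ \Sigma(jp_1+q_2)\ \longrightarrow\ e_{jp_1+q_2+q_1}=e_{(j+1)p_1}.$$
The double arrows are the two transports. The single arrows connect their prescribed initial and final states. They are allowed by Proposition \ref{turn} because of (\ref{split}). We then wait, with zero potential, until the total time is exactly $3j/\varepsilon$. This gives a smooth potential which steers $e_{jp_1}$ to $e_{(j+1)p_1}$.

Now let $N=N(j)$ tend to infinity with $j$, so slowly that for $j\ge j_0$ all the above statements apply and the total error of the $j$-th round trip is at most $j^{-N(j)+1}$. Performing the round trips $j=j_0,j_0+1,\dots$ one after the other, we obtain a potential $V^{\rm mod}$, equal to $0$ before the first one. The $j$-th round trip starts at a time $\tau_j\simeq j^2$, and its error is $O(j^{-\infty})$.

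For each $n$, the bounds of the two propositions show that $\|V^{\rm mod}\|_{C^n}\le C_n\varepsilon$ on all but finitely many round trips. Hence $V^{\rm mod}\in C_b^\infty$. For one prescribed $n$, we can make $\|V^{\rm mod}\|_{C^n}$ as small as we wish, by taking $\varepsilon$ small and then $N(j_0)$ and $j_0$ large.

\subsection{Insertion into the manifold}

Every $d$-dimensional manifold contains an embedded copy of $[-1,1]\times\T^{d-1}$, because $\T^{d-1}$ embeds in $\R^d$ as a hypersurface. If $M=\T^d$, we use the standard copy. Denote the coordinates by $(x,y_1,\dots,y_{d-1})$, and put
\begin{equation}\label{coord}
\theta=\frac x{4\nu},\qquad\phi=\frac{y_1}{5\nu},\qquad z=\frac{y_2}{4\nu},\qquad G(x):=1+\frac{25}{16}\tan^2\theta .
\end{equation}
Let $g$ be a smooth metric on $M$ such that
$$g=dx^2+G(x)^{-1}dy_1^2+dy_2^2+\dots+dy_{d-1}^2,\qquad|x|\le\tfrac78 .$$
If $M=\T^d$, we obtain $g$ by cutting off $G-1$ with a fixed function of $x$. Then $g\to g_{\rm flat}$ in $C^\infty$ as $\nu\to\infty$.

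On functions of $(x,y_1,y_2)$, direct computations give
\begin{align*}
G^{-\frac14}(-\Delta_g)G^{\frac14}&=-\partial_x^2-G\,\partial_{y_1}^2-\partial_{y_2}^2+W_1,&W_1&:=G^{\frac14}\big(G^{-\frac14}\big)'',\\
\frac1{16\nu^2}(\cos\theta)^{\frac12}P(\cos\theta)^{-\frac12}&=-\partial_x^2-G\,\partial_{y_1}^2-\partial_{y_2}^2+W_2,&W_2&:=-\frac{1+\cos^{-2}\theta}{64\nu^2}.
\end{align*}
Both $W_1$ and $W_2$ are $O(\nu^{-2})$ in $C^\infty([-1,1])$.

Fix smooth cut-off functions $\chi_0(x)$ and $\chi_1(x)$, supported in $|x|<\frac78$, with $\chi_0=1$ for $|x|\le\frac12$ and $\chi_1=1$ on the support of $\chi_0$. The potential $V^{\rm mod}$ and the states of Section \ref{sec4} contain only frequencies $m,l\in20\nu\Z$. So, through (\ref{coord}), they are $2\pi$-periodic in $y_1$ and $y_2$. Define on $M$
$$V:=\chi_1\left(W_2-W_1+\frac1{16\nu^2}V^{\rm mod}\Big(\frac t{16\nu^2},\theta,\phi,z\Big)\right),\qquad\CT w:=\chi_0\,G^{\frac14}(\cos\theta)^{\frac12}\,w .$$
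Choosing $\nu$ large, and then $V^{\rm mod}$ small, we obtain the required bounds on $g$ and $V$.

It remains to check that the cut-off $\chi_0$ is harmless. The function $u=(\cos\theta)^{1/2}\,Y_J^m|_{\phi=0}$ satisfies
$$\partial_\theta^2u=\left(\frac{m^2-\frac14}{\cos^2\theta}-\Big(J+\frac12\Big)^2\right)u .$$
Let $k\in\CC$ with $|k|\simeq j$. Since $c_1>\cos\frac1{16\nu}$, the coefficient on the right is $\gtrsim j^2$ for $|\theta|\ge\frac1{16\nu}$, that is, for $|x|\ge\frac14$. By the maximum principle, $e_k$ is exponentially small in $j$ for $|x|\ge\frac12$, and by the equation so are its derivatives on the support of $\chi_0$.

Each curve of Definition \ref{steer} involves $O(j^3)$ such functions, and each round trip lasts a time $O(j)$. So, up to exponentially small errors, $\CT$ is a constant multiple of an isometry on these functions and intertwines the model equation with Eq. (\ref{eq}), after the change of time $t=16\nu^2\tau$. Consequently, there are phases $\vartheta_j$ such that
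$$t_j:=16\nu^2\tau_j\simeq j^2,\qquad w_j:=e^{\ii\vartheta_j}\CT e_{jp_1}$$
satisfy assumptions (a) and (c) of Lemma \ref{crit}.

Finally, $w_j$ is an eigenfunction of the elliptic operator $-\Delta_g+\chi_1(W_2-W_1)$, up to an error $O(j^{-\infty})$ in every Sobolev norm. Its eigenvalue is $E(jp_1)/(16\nu^2)\simeq j^2$. Hence $\|w_j\|_s\lesssim j^s\simeq t_j^{s/2}$ for every $s\in\R$, which gives (b). By Lemma \ref{crit}, Eq. (\ref{eq}) has maximal growth. Theorem \ref{main2} is proved. \qed

\end{document}
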